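\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{hyp}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathcal{P}_2(\Omega)}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bX}{\boldsymbol{X}}
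\newcommand{\bY}{\boldsymbol{Y}}
\newcommand{\bZ}{\boldsymbol{Z}}
\newcommand{\mun}{\bmu_{\P_n}^{\gamma}}
\newcommand{\mup}{\mu_{\P}^{\gamma}}
\newcommand{\munp}{\hat{\bmu}_{n,p}^{\gamma}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Unif}{Unif}
\DeclareMathOperator{\TV}{TV}

\title{Optimal rates for penalized and unpenalized barycenters\\ in the Wasserstein space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The rate of convergence of the empirical Wasserstein barycenter of $n$ iid random measures on a convex body of $\R^d$ is studied in every dimension, for every convex penalty and every penalization parameter $\gamma\ge0$. If the random measure has a bounded density with positive probability, the error in the Bregman divergence of the penalty is $O(1/(\gamma n))$. The errors in $W_1$ and $W_2$ are $O(n^{-1/2})$ and $O(n^{-1/4})$ uniformly in $\gamma$, the unpenalized case included. Rates are also obtained for densities in $\LL^q$ and for arbitrary measures, and all these exponents are shown to be optimal for $d\ge2$. When each measure is only seen through $p$ sample points, the minimax rate in $W_1$ for $d\ge 2$ is found to be $n^{-1/2}+p^{-1/\max(d,4)}$ up to logarithmic factors, and the plug-in barycenter attains it.
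\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^d$ be a compact convex set with nonempty interior, and let $\PP$ be the set of probability measures on $\Omega$, with the Wasserstein distances $W_1$ and $W_2$. Given a distribution $\P$ on $\PP$, a convex penalty $E$ and a parameter $\gamma\ge0$, we consider a minimizer $\mup$ of
\begin{equation}\label{eq:J}
J_\P^\gamma(\mu)=F_\P(\mu)+\gamma E(\mu),\qquad F_\P(\mu)=\int W_2^2(\mu,\nu)\,d\P(\nu).
\end{equation}
For $\gamma=0$ this is a Wasserstein barycenter \cite{AC11,LGL17}. For $\gamma>0$ it is the penalized barycenter of Bigot, Cazelles and Papadakis \cite{BCP19}.

Two observation schemes are of interest. In the first, one observes iid random measures $\bnu_1,\dots,\bnu_n$ with law $\P$, and computes a minimizer $\mun$ for $\P_n=\frac1n\sum_i\delta_{\bnu_i}$. In the second, one only observes points $(\bX_{i,j})_{1\le i\le n,\,1\le j\le p_i}$ which, given the measures, are independent with $\bX_{i,j}\sim\bnu_i$. Each $\bnu_i$ is then replaced by $\hat\bnu_i=\frac1{p_i}\sum_j\delta_{\bX_{i,j}}$. The resulting minimizer is denoted by $\munp$, where $p=\min_ip_i$.

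The main estimate of \cite{BCP19} concerns the symmetric Bregman divergence $d_E$ of the penalty:
\begin{equation}\label{eq:old}
\E\, d_E^2(\mun,\mup)\le \frac{C}{\gamma^2n}.
\end{equation}
It is proved there for $d=1$, and for $d\ge2$ when $E$ contains a Sobolev norm of order $k>d-1$ and forces the density to be bounded below. We show that \eqref{eq:old} holds in every dimension and for every convex penalty. More importantly, as soon as $\P$ gives positive mass to the measures with a bounded density, we prove that
\begin{equation}\label{eq:new}
\E\, d_E^2(\mun,\mup)\le \frac{C}{\gamma^2n^2},\qquad
\E\, W_1^2(\mun,\mup)\le\frac Cn,\qquad
\E\, W_2^2(\mun,\mup)\le\frac C{\sqrt n},
\end{equation}
where $C$ depends neither on $E$ nor on $\gamma$. In particular, the usual unpenalized barycenter converges in $W_1$ at the parametric rate. No smoothness, lower bound on the densities or connectedness of the supports is required. Under the same hypothesis,
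\begin{equation}\label{eq:new2}
\E\, W_1^2(\munp,\mup)\le C\Big(\frac1n+\varepsilon_d(p)\Big),\qquad
\varepsilon_d(p)=\begin{cases}p^{-1/2}&\text{if } d\le3,\\ p^{-1/2}\log(1+p)&\text{if } d=4,\\ p^{-2/d}&\text{if } d\ge5.\end{cases}
\end{equation}
For $d\ge2$, no estimator improves on \eqref{eq:new} in the worst case, or on \eqref{eq:new2} by more than logarithmic factors.

\subsection{Related work in the literature}

\paragraph*{Penalized barycenters.}
Existence, uniqueness, stability and the bound \eqref{eq:old} are due to \cite{BCP19}. For the entropic penalty with $\gamma>0$ fixed, a central limit theorem is proved in \cite{CEK21} under regularity assumptions, and concentration bounds are given in \cite{Esc23}. Barycenters in which the transport cost is also regularized are studied in \cite{Chi23}.

\paragraph*{Rates for unpenalized barycenters.}
On the line, quantile functions reduce the problem to the estimation of a mean in a Hilbert space \cite{BGKL18}. In higher dimension, following \cite{ALP20}, the rate $\E W_2^2\le C/n$ is obtained in \cite{LPRS23} when all Brenier potentials issued from the unknown barycenter are $\lambda$-strongly convex and $\Lambda$-smooth with $\Lambda-\lambda<1$. Under conditions on the measures themselves, the best stated rate that we know of is $\E W_2\le Cn^{-1/30}$, due to Carlier, Delalande and M\'erigot \cite{CDM24}. It requires almost every measure to have a density bounded above and below on a sufficiently regular support, which implies our hypothesis. The same paper bounds the bias due to a penalty. For fixed measures seen through $p$ points, it bounds $\E W_2^2$ by $C\varepsilon_d(p)^{1/6}$, whereas the term that results from \eqref{eq:new2} is $\varepsilon_d(p)^{1/2}$. Faster rates in $p$ are proved in \cite{LZC26} for smooth densities bounded above and below and strongly convex potentials.

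\paragraph*{Quantitative stability of optimal transport.}
Building on the regularity estimates for convex functions of \cite{CDM25}, M\'erigot \cite{Mer26} and Ford \cite{For26} proved sharp coercivity and stability inequalities for transport from a bounded density. A multi-marginal version is given in \cite{HZ26}. For bounded densities, the deterministic inequality \eqref{eq:coercive} below follows from the estimates of \cite{For26}, and we do not claim it as new. It could also be combined with the leave-one-out method of \cite{SSSS10}, which is the method of \cite{CDM24}, to get bounds in expectation. We use instead a randomized form of the inequality, which gives the optimal exponent for every $\LL^q$ class as well as exponential tails.

\paragraph*{Probabilistic and geometric tools.}
Comparing a Rademacher sum of Lipschitz functions with a random linear function is the idea of vector contraction inequalities, see \cite{Mau16}. Our lower bound in $n$ is a random version of an instability example of \cite{CDM24}. The lower bound in $p$ combines priors with matching moments, as in \cite{LNS99}, with snowflake curves of Koch--Ces\`aro type, as in \cite{Ass83}.

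\subsection{Contributions and structure of the paper}

\begin{enumerate}
\item[-] Section \ref{sec:def} fixes the notation and states the two tools of the paper, a subgradient inequality and a Gaussian comparison inequality.
\item[-] Section \ref{sec:stab} gives uniqueness and stability results that are uniform in $\gamma$.
\item[-] Section \ref{sec:conv} contains the main result, Theorem \ref{th:main}, together with bounds on the bias and on the effect of sampling each measure. It ends with the minimax lower bounds.
\item[-] Section \ref{sec:discuss} draws the consequences for estimating $\mu_\P^0$ and lists what is left open.
\item[-] The proofs are in Appendix \ref{app}.
\end{enumerate}

\section{Definitions, notation and first results}\label{sec:def}

\subsection{Wasserstein distances and duality}

We assume that $0\in\Omega$, and set $D=\diam(\Omega)$, $L=2D$ and $\langle f,\mu\rangle=\int f\,d\mu$. Recall that $W_2^2\le DW_1$. For $\phi\in C(\Omega)$, let $\phi^c(y)=\min_{x\in\Omega}\{|x-y|^2-\phi(x)\}$. Let $\KK\subset C(\Omega)^2$ be the compact convex set of pairs $(\phi,\psi)$ of $L$-Lipschitz functions such that $\phi(0)=0$, $\|\psi\|_\infty\le3D^2$ and $\psi\le\phi^c$. Kantorovich duality \cite{Vil03} gives
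\[
W_2^2(\mu,\nu)=\max_{\phi\in C(\Omega)}\big\{\langle\phi,\mu\rangle+\langle\phi^c,\nu\rangle\big\}=\max_{(\phi,\psi)\in\KK}\big\{\langle\phi,\mu\rangle+\langle\psi,\nu\rangle\big\}.
\]
A maximizer $\phi$ is called a \emph{Kantorovich potential} from $\mu$ to $\nu$. It follows that
\begin{equation}\label{eq:lip}
|W_2^2(\mu,\nu)-W_2^2(\mu',\nu)|\le L\,W_1(\mu,\mu').
\end{equation}

\subsection{Penalties and classes of random measures}

The following is assumed throughout.

\begin{hyp}\label{hyp:E}
The penalty $E:\PP\to[0,+\infty]$ is convex and lower semicontinuous, and its domain $\DD(E)=\{E<+\infty\}$ is nonempty. When $\gamma=0$ we take $E=0$.
\end{hyp}

By compactness, $J_\P^\gamma$ has a minimizer. If there are several, our upper bounds hold for any choice among them, measurable in the data.

\begin{defi}[Bregman divergence]
For $\mu,\eta\in\DD(E)$, let
\[
d_E(\mu,\eta)=-E'(\mu;\eta)-E'(\eta;\mu)\in[0,+\infty],\qquad E'(\mu;\eta)=\lim_{t\downarrow0}\frac{E(\mu+t(\eta-\mu))-E(\mu)}t.
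\]
\end{defi}

For differentiable $E$ this is the divergence $\langle\nabla E(\mu)-\nabla E(\eta),\mu-\eta\rangle$ of \cite{BCP19}. In terms of densities, the \emph{quadratic penalty} $\frac12\int_\Omega f^2$ gives $d_E=\int_\Omega(f-g)^2$. The \emph{entropic penalty} $\int_\Omega(f\log f-f+1)$ gives $d_E=\int_\Omega(f-g)\log(f/g)$, by monotone convergence and with no lower bound on $f$ or $g$.

\begin{defi}
For $q\in(1,\infty]$, let $\|\nu\|_q$ be the $\LL^q$ norm of the density of $\nu$, or $+\infty$ if $\nu$ has no density. Let $\|\nu\|_1=1$ for every $\nu\in\PP$. For $q\in[1,\infty]$, $\alpha\in(0,1]$ and $M>0$, set
\[
\CC_q(\alpha,M)=\big\{\P:\ \P(\|\nu\|_q\le M)\ge\alpha\big\},\qquad \theta=1-\frac1q\in[0,1].
\]
\end{defi}

Thus $\CC_1(1,1)$ contains every distribution. A distribution that gives positive mass to the measures with a bounded density lies in some $\CC_\infty(\alpha,M)$. Unless otherwise stated, $c$ and $C$ are positive constants that depend only on $\Omega,q,\alpha,M$. They never depend on $E$, $\gamma$, $n$ or $p$.

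\subsection{Subgradient inequality}

\begin{defi}
Let $\mu_*$ minimize $J_\P^\gamma$. A \emph{dual family} for $\mu_*$ is a Borel map $\nu\mapsto\phi_\nu\in C(\Omega)$, with $\Lip(\phi_\nu)\le L$ and $\phi_\nu(0)=0$, such that
\begin{enumerate}
\item[(a)] $\phi_\nu$ is a Kantorovich potential from $\mu_*$ to $\nu$ for $\P$-almost every $\nu$;
\item[(b)] $\mu_*$ minimizes $\mu\mapsto\langle\bar\phi,\mu\rangle+\gamma E(\mu)$, where $\bar\phi=\int\phi_\nu\,d\P(\nu)$.
\end{enumerate}
\end{defi}

The next statement extends the optimality conditions of \cite{BCP19,CDM24} to arbitrary convex penalties.

\begin{proposition}\label{prop:dual}
Every minimizer $\mu_*$ of $J_\P^\gamma$ has a dual family. For any such family, any distribution $\Q$ on $\PP$ and any minimizer $\mu$ of $J_\Q^\gamma$,
\begin{equation}\label{eq:subgrad}
\gamma\, d_E(\mu,\mu_*)\le\langle\bar\phi,\mu-\mu_*\rangle+F_\Q(\mu_*)-F_\Q(\mu).
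\end{equation}
\end{proposition}

\subsection{Gaussian comparison inequality}

Let $\mu_*,\nu\in\PP$ be arbitrary, and let $\phi$ be a Kantorovich potential from $\mu_*$ to $\nu$. The gap between $W_2^2(\cdot,\nu)$ and its tangent at $\mu_*$, and the convex conjugate of this gap, are
\begin{align*}
B_\nu(\mu)&=W_2^2(\mu,\nu)-W_2^2(\mu_*,\nu)-\langle\phi,\mu-\mu_*\rangle,\\
B_\nu^*(f)&=\sup_{\mu\in\PP}\big\{\langle f,\mu-\mu_*\rangle-B_\nu(\mu)\big\},\qquad f\in C(\Omega).
\end{align*}
Both are nonnegative. With $\bZ$ a standard Gaussian vector in $\R^d$, define for $y\in\R^d$ and $s>0$
\[
u(y)=\max_{x\in\Omega}\{2x\cdot y-|x|^2+\phi(x)\},\qquad
\omega_\nu(s)=\int\E\big[u(y+s\bZ)-u(y)\big]\,d\nu(y).
\]
The convex function $u/2$ is a Brenier potential from $\nu$ to $\mu_*$, so $\omega_\nu$ measures the growth of this potential under the heat flow.

\begin{thm}\label{th:gauss}
Let $f_1,\dots,f_N$ be Lipschitz functions on $\Omega$ with $\sum_j\Lip(f_j)^2\le s^2$, and let $\epsilon_1,\dots,\epsilon_N$ be independent uniform signs. Then, for every $q\in[1,\infty]$,
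\begin{equation}\label{eq:gauss}
\E\, B_\nu^*\Big(\sum_{j}\epsilon_jf_j\Big)\le\omega_\nu(s)\le A\|\nu\|_q\,s^{1+\theta},
\end{equation}
where $A=L\max\{\sqrt d,\Per(\Omega)/2\}$ and $\Per(\Omega)$ is the perimeter of $\Omega$.
\end{thm}

For $N=1$ this gives $B_\nu^*(f)\le2\omega_\nu(s)$ whenever $\Lip(f)\le s$. By the Kantorovich--Rubinstein formula,
\begin{equation}\label{eq:W1}
s\,W_1(\mu,\mu_*)\le B_\nu(\mu)+2\omega_\nu(s)\qquad\text{for all }s>0.
\end{equation}
If $q>1$ and $\|\nu\|_q<\infty$, the choice $s^\theta=W_1(\mu,\mu_*)/(4A\|\nu\|_q)$ yields
\begin{equation}\label{eq:coercive}
B_\nu(\mu)\ge\tfrac12\,(4A\|\nu\|_q)^{-1/\theta}\;W_1(\mu,\mu_*)^{1+1/\theta}.
\end{equation}

\section{Uniqueness and stability of penalized barycenters}\label{sec:stab}

Let $\mathcal T_{W_1}(\P,\Q)$ be the optimal transport cost between $\P$ and $\Q$ for the ground cost $W_1$, and let $\TV(\P,\Q)=\sup_{\cA}|\P(\cA)-\Q(\cA)|$.

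\begin{thm}\label{th:stab}
Let $\P\in\CC_q(\alpha,M)$ with $q>1$, and let $\gamma\ge0$. Then $J_\P^\gamma$ has a unique minimizer, and for every distribution $\Q$ on $\PP$,
\[
\gamma\, d_E(\mu_\Q^\gamma,\mup)+W_1(\mu_\Q^\gamma,\mup)^{1+1/\theta}\le C\min\big\{\mathcal T_{W_1}(\P,\Q),\ \TV(\P,\Q)^{1+\theta}\big\}.
\]
\end{thm}

The bound on $\gamma d_E$ by a transport cost is Theorem 3.3 of \cite{BCP19}, where $\P$ and $\Q$ are uniform on $n$ measures. The $W_1$ term remains informative when $\gamma\to0$. For $q=\infty$ it gives $W_2\le C\min\{\mathcal T_{W_1}^{1/4},\TV^{1/2}\}$, to be compared with the exponents $1/6$ and $1/5$ of \cite{CDM24}. The exponent $1/4$ is that of \cite{Mer26,HZ26}.

Theorem \ref{th:stab} does not give a useful rate for $\Q=\P_n$. Indeed, $\TV(\P,\P_n)=1$ if $\P$ has no atoms, and $\mathcal T_{W_1}(\P,\P_n)$ is a transport cost on an infinite-dimensional space.

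\section{Convergence properties of penalized empirical barycenters}\label{sec:conv}

\subsection{Convergence of \texorpdfstring{$\mup$ towards $\mu_\P^0$}{the bias}}

\begin{thm}\label{th:bias}
Let $\P\in\CC_q(\alpha,M)$ with $q>1$, and assume that $\mu_\P^0\in\DD(E)$. Then
\[
W_1(\mup,\mu_\P^0)^{1+1/\theta}\le C\gamma\,\big(E(\mu_\P^0)-E(\mup)\big)\le C\gamma\,E(\mu_\P^0).
\]
\end{thm}

\subsection{Convergence of \texorpdfstring{$\mun$ and $\munp$ towards $\mup$}{the variance}}

\begin{thm}[Main theorem]\label{th:main}
Let $d\ge1$, $q\in[1,\infty]$, $\P\in\CC_q(\alpha,M)$ and $\gamma\ge0$. For all $n\ge1$ and $t\ge1$, with probability at least $1-e^{-t}$,
\[
\gamma\, d_E(\mun,\mup)\le C\Big(\frac tn\Big)^{1-\frac1{2q}}
\qquad\text{and}\qquad
W_1(\mun,\mup)\le C\Big(\frac tn\Big)^{\frac12-\frac1{2q}}.
\]
\end{thm}

Integrating the tails gives all moments. The case $q=1$, which asks nothing of $\P$, gives \eqref{eq:old} for every $d$ and every $E$. The case $q=\infty$ gives \eqref{eq:new}.

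\begin{thm}\label{th:two}
Under the assumptions of Theorem \ref{th:main},
\[
\E\Big[\gamma\, d_E(\munp,\mup)+W_1(\munp,\mup)^{1+1/\theta}\Big]\le C\Big(n^{-1+\frac1{2q}}+\varepsilon_d(p)\Big),
\]
where the $W_1$ term is omitted if $q=1$.
\end{thm}

We shall see that the rate $n^{-1/4}$ in $W_2$ cannot be improved on $\CC_\infty(\alpha,M)$. It becomes $n^{-1/2}$ under a one-sided curvature condition on a dual family, of the kind used in the variance inequality of \cite{CMRS20}.

\begin{thm}\label{th:W2}
Let $\gamma\ge0$ and $\alpha,\lambda>0$. Assume that $\mup$ has a dual family such that $x\mapsto(1-\lambda)|x|^2-\phi_\nu(x)$ is convex on $\Omega$ with $\P$-probability at least $\alpha$. Then, with $C=C(\Omega,\alpha,\lambda)$,
\[
\E\, W_2^2(\mun,\mup)\le\frac Cn,\qquad \E\, W_2^2(\munp,\mup)\le C\Big(\frac1n+\varepsilon_d(p)\Big).
\]
\end{thm}

Unlike \cite{LPRS23}, this result needs no upper bound on the Hessians of the potentials. On the other hand, it assumes compact supports and its constant depends on $d$.

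\subsection{Optimality of the rates}

In this subsection $\alpha\in(0,1)$ is arbitrary, and $M\ge M_0$ for a constant $M_0=M_0(\Omega,\alpha)$. The distributions produced below have unique minimizers.

\begin{thm}\label{th:lown}
Let $\tilde\bmu$ denote an arbitrary estimator based on $\bnu_1,\dots,\bnu_n$, with values in $\DD(E)$ when the loss is $d_E$.
\begin{enumerate}
\item[(i)] Let $d\ge2$, $q\in[1,\infty]$ and $r\in\{1,2\}$. For every $\tilde\bmu$ there is $\P\in\CC_q(\alpha,M)$ such that
\[
\E\, W_r(\tilde\bmu,\mu_\P^0)\ge c\,n^{-\frac1r\left(\frac12-\frac1{2q}\right)}.
\]
\item[(ii)] Let $d\ge2$ and $q\in[1,\infty]$. For each $n$ there is a penalty $E$ such that, for every $\tilde\bmu$, some $\P\in\CC_q(\alpha,M)$ satisfies $\E\, d_E(\tilde\bmu,\mu_\P^1)\ge c\,n^{-1+\frac1{2q}}$.
\item[(iii)] Let $d\ge1$, let $E$ be the quadratic or the entropic penalty, and let $1/n\le\gamma\le\gamma_0$ for a constant $\gamma_0=\gamma_0(\Omega)>0$. For every $\tilde\bmu$ there is $\P\in\CC_\infty(1,M)$ such that $\E\, d_E(\tilde\bmu,\mup)\ge c/(\gamma n)$.
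\end{enumerate}
\end{thm}

\begin{thm}\label{th:lowp}
Let $d\ge2$ and $p_1=\dots=p_n=p$. For every estimator $\tilde\bmu$ based on the points $(\bX_{i,j})$, there is $\P\in\CC_\infty(\alpha,M)$ such that
\[
\E\, W_1(\tilde\bmu,\mu_\P^0)\ge c\Big(\frac1{\sqrt n}+\frac{p^{-1/\max(d,4)}}{\log^{\kappa}(4np)}\Big),
\]
where $\kappa=1$ if $d\ge4$ and $\kappa=12$ if $d\in\{2,3\}$.
\end{thm}

In dimensions two and three, the empirical measure of $p$ points converges in $W_1$ at rate $p^{-1/d}$, up to a logarithm. The barycenter is therefore strictly harder to estimate than the measures that it averages. The reason is that an undetectable imbalance of mass $p^{-1/2}$ can be forced to travel along a curve of length close to $p^{1/4}$.

\section{Discussion}\label{sec:discuss}

\paragraph*{Estimation of the barycenter.}
For $\P\in\CC_\infty(\alpha,M)$, Theorems \ref{th:bias} and \ref{th:two} give
\[
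\E\, W_1^2(\munp,\mu_\P^0)\le C\Big(\frac1n+\varepsilon_d(p)+\gamma E(\mu_\P^0)\Big).
\]
By Theorem \ref{th:lowp}, for $d\ge2$ this is the minimax rate up to logarithmic factors, as long as the last term does not dominate. This includes $\gamma=0$.

\paragraph*{Estimation of its density.}
Let $E$ be the quadratic penalty, and assume that $\mu_\P^0$ is unique, with density $f^0\in\LL^2(\Omega)$. Write $f^\gamma$ and $\hat f$ for the densities of $\mup$ and $\munp$. Theorem \ref{th:two} gives
\[
\E\|\hat f-f^0\|_{\LL^2}^2\le\frac C\gamma\Big(n^{-1+\frac1{2q}}+\varepsilon_d(p)\Big)+2\|f^\gamma-f^0\|^2_{\LL^2}.
\]
The inequality $J_\P^\gamma(\mup)\le J_\P^\gamma(\mu_\P^0)$ shows that $\|f^\gamma\|_{\LL^2}\le\|f^0\|_{\LL^2}$, and that every limit point of $\mup$ as $\gamma\to0$ minimizes $F_\P$. Hence $f^\gamma\to f^0$ weakly, and then strongly, in $\LL^2$. For $q=\infty$, the estimator is thus consistent in every dimension if
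\[
\gamma\to0,\qquad\gamma n\to\infty,\qquad\gamma/\varepsilon_d(p)\to\infty.
\]
For $q=1$ the second condition becomes $\gamma^2n\to\infty$. The corresponding result of \cite[Section 5]{BCP19} is stated for $d<4$. It requires $\gamma^2n\to\infty$, $\gamma^2\sqrt p\to\infty$, a Sobolev penalty and a positive lower bound on $f^0$.

\paragraph*{What is left open.}
A logarithmic gap remains between Theorems \ref{th:two} and \ref{th:lowp}, and we do not determine the optimal dependence on $p$ for the losses $W_2$ and $d_E$. Except in Theorem \ref{th:lown}(iii), the lower bounds use discrete measures with probability up to $1-\alpha$. They do not exclude faster rates on smaller classes, for instance when all densities are bounded above and below on $\Omega$.

\appendix

\section{Proofs of the paper}\label{app}

\subsection{Proof of the subgradient inequality}

\begin{proof}[Proof of Proposition \ref{prop:dual}]
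Let $\Pi$ be the set of probability measures on $\PP\times\KK$ with first marginal $\P$. It is convex and weakly compact. For $\mu\in\DD(E)$ and $\pi\in\Pi$, set
\[
\mathcal L(\mu,\pi)=\int\big(\langle\phi,\mu\rangle+\langle\psi,\nu\rangle\big)\,d\pi(\nu,\phi,\psi)+\gamma E(\mu).
\]
By duality, $\mathcal L(\mu,\pi)\le J_\P^\gamma(\mu)$. Choosing for each $\nu$ the first $\epsilon$-optimal pair in a dense sequence of $\KK$ shows that $\sup_\pi\mathcal L(\mu,\pi)=J_\P^\gamma(\mu)$. The function $\mathcal L$ is convex in $\mu$, and affine and continuous in the variable $\pi$, which ranges over a compact convex set. Ky Fan's minimax theorem \cite[Theorem 2]{Fan53} therefore provides $\pi\in\Pi$ with $\inf_\mu\mathcal L(\mu,\pi)=J_\P^\gamma(\mu_*)$.

Let $(\phi_\nu,\psi_\nu)$ be the conditional mean of $(\phi,\psi)$ given $\nu$ under $\pi$. It is Borel in $\nu$ and belongs to $\KK$. Both inequalities in
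\[
J_\P^\gamma(\mu_*)=\inf_\mu\mathcal L(\mu,\pi)\le\mathcal L(\mu_*,\pi)\le J_\P^\gamma(\mu_*)
\]
must be equalities. The first gives (b) and the second gives (a).

Now let $\mu$ minimize $J_\Q^\gamma$. By (b), $\gamma E'(\mu_*;\mu)\ge-\langle\bar\phi,\mu-\mu_*\rangle$. For $\mu_t=\mu+t(\mu_*-\mu)$, the minimality of $\mu$ and the convexity of $F_\Q$ give
\[
\gamma\big(E(\mu_t)-E(\mu)\big)\ge F_\Q(\mu)-F_\Q(\mu_t)\ge t\big(F_\Q(\mu)-F_\Q(\mu_*)\big).
\]
Hence $\gamma E'(\mu;\mu_*)\ge F_\Q(\mu)-F_\Q(\mu_*)$. Adding the two bounds proves \eqref{eq:subgrad}.
\end{proof}

\subsection{Proof of the Gaussian comparison inequality}

We use the Sudakov--Fernique inequality \cite[Theorem 2.2.3]{AT07}. It states that if two bounded separable Gaussian processes $(U_x)$ and $(V_x)$ have the same mean function, and $\operatorname{Var}(U_x-U_{x'})\le\operatorname{Var}(V_x-V_{x'})$ for all $x,x'$, then $\E\sup_xU_x\le\E\sup_xV_x$.

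\begin{proof}[Proof of Theorem \ref{th:gauss}]
For $f\in C(\Omega)$, let
\[
u_f(y)=\max_{x\in\Omega}\{2x\cdot y-|x|^2+\phi(x)+f(x)\}=|y|^2-(\phi+f)^c(y),
\]
so that $u_0=u$. Testing the dual problem with $\phi+f$ gives
\[
B_\nu(\mu)=W_2^2(\mu,\nu)-\langle\phi,\mu\rangle-\langle\phi^c,\nu\rangle\ge\langle f,\mu\rangle-\langle u_f-u,\nu\rangle.
\]
Hence $B_\nu^*(f)\le\langle u_f-u,\nu\rangle-\langle f,\mu_*\rangle$.

Take $f=\sum_j\epsilon_jf_j$, so that the last term has mean zero. Let $g=\sqrt{\pi/2}\sum_jg_jf_j$, where the $g_j$ are independent standard Gaussian variables. We may write $g_j=\epsilon_j|g_j|$, and then $\E[g\mid\epsilon_1,\dots,\epsilon_N]=f$. Since $f\mapsto u_f(y)$ is convex, $\E u_f(y)\le\E u_g(y)$. Moreover,
\[
\operatorname{Var}\big(g(x)-g(x')\big)\le\tfrac\pi2s^2|x-x'|^2\le\operatorname{Var}\big(2s\bZ\cdot(x-x')\big).
\]
The Sudakov--Fernique inequality gives
\[
\E u_g(y)\le\E\max_{x\in\Omega}\{2x\cdot(y+s\bZ)-|x|^2+\phi(x)\}=\E u(y+s\bZ).
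\]
Integrating against $\nu$ proves the first inequality in \eqref{eq:gauss}.

For the second, let $\Theta(y)=\E u(y+s\bZ)-u(y)$. As $u$ is convex and $L$-Lipschitz on $\R^d$, we have $0\le\Theta\le Ls\sqrt d$. This settles the case $q=1$. For $\tau>0$, the function $v_\tau(y)=\E u(y+\sqrt\tau\bZ)$ is smooth and $L$-Lipschitz, and $\partial_\tau v_\tau=\frac12\Delta v_\tau$. By the divergence theorem,
\[
\int_\Omega\Theta\,dy=\frac12\int_0^{s^2}\!\!\int_\Omega\Delta v_\tau\,dy\,d\tau\le\frac{s^2}2L\Per(\Omega).
\]
For $q>1$, H\"older's inequality now gives
$\omega_\nu(s)\le\|\nu\|_q\|\Theta\|_{\infty}^{1-\theta}\|\Theta\|_{\LL^1(\Omega)}^{\theta}\le A\|\nu\|_qs^{1+\theta}$.
\end{proof}

\subsection{Proof of the stability and bias bounds}

From now on, $B_\nu$, $B^*_\nu$ and $\omega_\nu$ are built from a minimizer $\mu_*$ and the potentials $\phi_\nu$ of a dual family. We discard the $\P$-null set where (a) fails. If $\P\in\CC_q(\alpha,M)$ and $q>1$, then \eqref{eq:coercive} gives
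\begin{equation}\label{eq:avg}
F_\P(\mu)-F_\P(\mu_*)-\langle\bar\phi,\mu-\mu_*\rangle=\int B_\nu(\mu)\,d\P(\nu)\ge c\,W_1(\mu,\mu_*)^{1+1/\theta}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:stab}]
Let $\mu_*=\mup$, $\mu=\mu_\Q^\gamma$ and $g(\nu)=W_2^2(\mu,\nu)-W_2^2(\mu_*,\nu)$. Adding \eqref{eq:subgrad} and \eqref{eq:avg} gives
\[
\gamma\, d_E(\mu,\mu_*)+c\,W_1(\mu,\mu_*)^{1+1/\theta}\le\int g\,d(\P-\Q).
\]
Taking $\Q=\P$ proves uniqueness. By \eqref{eq:lip}, $g$ is $2L$-Lipschitz for $W_1$, so the right-hand side is at most $2L\mathcal T_{W_1}(\P,\Q)$. Also $|g|\le LW_1(\mu,\mu_*)$, so it is at most $2L\TV(\P,\Q)W_1(\mu,\mu_*)$. The latter bound implies $W_1(\mu,\mu_*)\le C\TV(\P,\Q)^\theta$, and we substitute this back into it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bias}]
Use a dual family for $\mu_*=\mu_\P^0$. By (b), $\langle\bar\phi,\mu-\mu_*\rangle\ge0$ for all $\mu$. Then \eqref{eq:avg} and the minimality of $\mup$ give
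\[
c\,W_1(\mup,\mu_\P^0)^{1+1/\theta}\le F_\P(\mup)-F_\P(\mu_\P^0)\le\gamma\big(E(\mu_\P^0)-E(\mup)\big).\qedhere
\]
\end{proof}

\subsection{Proof of the convergence rates}

Let $\mu_*=\mup$ and $\bxi=\frac1n\sum_i(\bar\phi-\phi_{\bnu_i})$. For $\Q=\P_n$, the right-hand side of \eqref{eq:subgrad} is
\begin{equation}\label{eq:Gamma}
\Gamma(\mu)=\langle\bar\phi,\mu-\mu_*\rangle+F_{\P_n}(\mu_*)-F_{\P_n}(\mu)=\langle\bxi,\mu-\mu_*\rangle-\frac1n\sum_{i=1}^nB_{\bnu_i}(\mu).
\end{equation}

\begin{lemma}\label{lem:key}
Let $\theta\in[0,1]$ and $A'>0$. Let $\cA$ be a Borel set with $\P(\cA)\ge\alpha$, such that $\omega_\nu(s)\le A's^{1+\theta}$ for all $\nu\in\cA$ and $s>0$. Set $b(\mu)=\inf_{\nu\in\cA}B_\nu(\mu)$. For $t\ge1$, with probability at least $1-e^{-t}$,
\[
\boldsymbol R:=\sup_{\mu\in\PP}\Big\{\Gamma(\mu)+\frac\alpha8\,b(\mu)\Big\}\le C\Big(\frac tn\Big)^{\frac{1+\theta}2},\qquad C=C(D,\alpha,A').
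\]
\end{lemma}

\begin{proof}
By \eqref{eq:lip}, both $\Gamma$ and $b$ are at most $2LD$. We may therefore assume that $\alpha n\ge16$. Put $r_n=n^{-(1+\theta)/2}$ and $I=\{i:\bnu_i\in\cA\}$.

\emph{Step 1: a bound in expectation.} Fix $i$, and condition on $\bnu_i=\nu\in\cA$. By convexity,
\[
B_\nu^*\Big(\frac4\alpha\bxi\Big)\le\frac12B_\nu^*\Big(\frac8{\alpha n}\sum_{j\ne i}(\bar\phi-\phi_{\bnu_j})\Big)+\frac12B_\nu^*\Big(\frac8{\alpha n}(\bar\phi-\phi_\nu)\Big).
\]
The last term is at most $\omega_\nu(16L/(\alpha n))$, by the case $N=1$ of Theorem \ref{th:gauss}. Let $(\bnu_j')$ be an independent copy of the sample, and let $f_j=\frac8{\alpha n}(\phi_{\bnu_j'}-\phi_{\bnu_j})$. These functions are independent, symmetric in law, and $16L/(\alpha n)$-Lipschitz. Jensen's inequality, symmetry, and Theorem \ref{th:gauss} applied conditionally on the $f_j$ give
\[
\E\, B_\nu^*\Big(\frac8{\alpha n}\sum_{j\ne i}(\bar\phi-\phi_{\bnu_j})\Big)\le\E\, B_\nu^*\Big(\sum_{j\ne i}\epsilon_jf_j\Big)\le\omega_\nu\Big(\frac{16L}{\alpha\sqrt n}\Big).
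\]
Hence the nonnegative variable $\boldsymbol S=\frac1n\sum_{i\in I}B^*_{\bnu_i}(4\bxi/\alpha)$ satisfies $\E\boldsymbol S\le C_0r_n$, with $C_0=C_0(D,\alpha,A')$.

\emph{Step 2: a set of good samples.} By Chebyshev's inequality, the event $|I|<\alpha n/2$ has probability at most $4/(\alpha n)\le1/4$. By Markov's inequality, the event $\boldsymbol S>4C_0r_n$ has probability at most $1/4$. Outside these two events, \eqref{eq:Gamma} gives for every $\mu$
\begin{align}
\Gamma(\mu)&\le\langle\bxi,\mu-\mu_*\rangle-\frac{\alpha}{2|I|}\sum_{i\in I}B_{\bnu_i}(\mu)\nonumber\\
&\le\frac\alpha{4|I|}\sum_{i\in I}B^*_{\bnu_i}\Big(\frac4\alpha\bxi\Big)-\frac\alpha4b(\mu)\ \le\ 2C_0r_n-\frac\alpha4b(\mu).\label{eq:good}
\end{align}
By inner regularity, there is a compact set $\mathcal G\subset\PP^n$ of probability at least $1/3$ on which \eqref{eq:good} holds for every $\mu$.

\emph{Step 3: concentration.} Let $\boldsymbol H$ be the least number of measures in $(\bnu_1,\dots,\bnu_n)$ that must be replaced to obtain an element of $\mathcal G$. Replacing one measure changes $\boldsymbol H$ by at most $1$. By McDiarmid's inequality \cite{McD89}, each of the events $\pm(\boldsymbol H-\E\boldsymbol H)\ge x$ has probability at most $e^{-2x^2/n}$. Since $\boldsymbol H=0$ with probability at least $1/3$, we get $\E\boldsymbol H\le\sqrt{n\log(3)/2}$. Thus $\boldsymbol H\le2\sqrt{nt}$ with probability at least $1-e^{-t}$.

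By \eqref{eq:lip} and the first expression in \eqref{eq:Gamma}, replacing one measure changes $\Gamma(\mu)$ by at most $2LW_1(\mu,\mu_*)/n$. When $\boldsymbol H\le2\sqrt{nt}$, we therefore have for every $\mu$
\[
\Gamma(\mu)\le2C_0r_n-\frac\alpha4b(\mu)+4L\sqrt{t/n}\;W_1(\mu,\mu_*).
\]
Finally, \eqref{eq:W1} gives $sW_1(\mu,\mu_*)\le b(\mu)+2A's^{1+\theta}$. With $s=32L\alpha^{-1}\sqrt{t/n}$, the last term of the display is at most $\frac\alpha8b(\mu)+C(t/n)^{(1+\theta)/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By \eqref{eq:gauss}, Lemma \ref{lem:key} applies with $\cA=\{\|\nu\|_q\le M\}$ and $A'=AM$. By \eqref{eq:subgrad},
\begin{equation}\label{eq:fin1}
\gamma\, d_E(\mun,\mu_*)+\frac\alpha8b(\mun)\le\boldsymbol R.
\end{equation}
This proves the first bound, since $(1+\theta)/2=1-1/(2q)$. The second is trivial for $q=1$. For $q>1$ it follows from \eqref{eq:fin1}, because $b(\mu)\ge cW_1(\mu,\mu_*)^{1+1/\theta}$ by \eqref{eq:coercive}.
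\end{proof}

\begin{proof}[Proof of Theorem \ref{th:two}]
Let $\boldsymbol\Delta=\frac1n\sum_i\sup_\mu|W_2^2(\mu,\hat\bnu_i)-W_2^2(\mu,\bnu_i)|$. Applying \eqref{eq:subgrad} with $\Q=\frac1n\sum_i\delta_{\hat\bnu_i}$ gives
\begin{equation}\label{eq:fin2}
\gamma\, d_E(\munp,\mu_*)+\frac\alpha8b(\munp)\le\boldsymbol R+2\boldsymbol\Delta.
\end{equation}
Lemma \ref{lem:key} gives $\E\boldsymbol R\le Cn^{-(1+\theta)/2}$. By duality, the $i$-th supremum in $\boldsymbol\Delta$ is at most $\sup_\phi|\langle\phi^c,\hat\bnu_i-\bnu_i\rangle|$. Each $\phi^c$ is of the form $|y|^2-u(y)$ with $u$ convex and $L$-Lipschitz. If $\hat\bnu$ is the empirical measure of $p$ iid points drawn from any $\nu\in\PP$, then
\[
\E\sup\big\{|\langle u,\hat\bnu-\nu\rangle|:\ u\text{ convex and $L$-Lipschitz}\big\}\le C(\Omega)\,\varepsilon_d(p).
\]
This known estimate follows by chaining from Bronshtein's entropy bound \cite{Bro76}; see the proof of \cite[Theorem 2]{CRL20}. The single function $|y|^2$ contributes at most $D^2p^{-1/2}$. Conditioning on the $\bnu_i$, we obtain $\E\boldsymbol\Delta\le C\varepsilon_d(p)$, and we conclude with \eqref{eq:coercive} as before.
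\end{proof}

\begin{proof}[Proof of Theorem \ref{th:W2}]
Let $\cA$ be the set of $\nu$ for which the convexity condition holds. For $\nu\in\cA$, the function maximized in the definition of $u(y)$ is $2\lambda$-strongly concave. If $S(y)$ is its maximizer, then
\begin{equation}\label{eq:sc}
2x\cdot y-|x|^2+\phi_\nu(x)\le u(y)-\lambda|x-S(y)|^2\qquad(x\in\Omega,\ y\in\R^d).
\end{equation}
Adding $2x\cdot v$ and maximizing over $x$ gives $u(y+v)\le u(y)+2S(y)\cdot v+|v|^2/\lambda$. Hence $\omega_\nu(s)\le ds^2/\lambda$.

Inequality \eqref{eq:sc} also reads $|x-y|^2-\phi_\nu(x)-\phi_\nu^c(y)\ge\lambda|x-S(y)|^2$. Integrating it against an optimal plan between $\mu$ and $\nu$ gives $B_\nu(\mu)\ge\lambda W_2^2(\mu,S_\#\nu)$. Taking $\mu=\mu_*$ shows that $S_\#\nu=\mu_*$, so $b(\mu)\ge\lambda W_2^2(\mu,\mu_*)$. We conclude from Lemma \ref{lem:key} with $\theta=1$, together with \eqref{eq:fin1} and \eqref{eq:fin2}.
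\end{proof}

\subsection{Proof of the lower bounds in \texorpdfstring{$n$}{n}}

After a translation and a dilation, we may assume that $\Omega\supset[-11,11]^d$. This only affects constants; for the quadratic and entropic penalties it multiplies $\gamma$ by a constant. We use two standard facts.

\emph{Le Cam's inequality.} Suppose that the laws of the data under two distributions are at total variation distance at most $1/2$, and that their targets are at distance $\varrho$ in some metric. Then every estimator has expected error at least $\varrho/4$ under one of them.

\emph{Multi-marginal formulation} \cite[Section 4]{AC11}. Let $\P=\sum_j\lambda_j\delta_{\nu_j}$ be finitely supported. Let $(\bY_j)$ be a coupling of the $\nu_j$ that maximizes $\E|\sum_j\lambda_j\bY_j|^2$, or equivalently minimizes $\sum_{j,k}\lambda_j\lambda_k\E|\bY_j-\bY_k|^2$. Then the law of $\sum_j\lambda_j\bY_j$ is a barycenter of $\P$.

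All the distributions below charge a measure with a bounded density, so their minimizers are unique by Theorem \ref{th:stab}.

\begin{proof}[Proof of Theorem \ref{th:lown}]
(i) Let $\beta=1-\alpha$ and $a=\alpha/(8\sqrt n)$. Let $v_t=e_1+te_2/2$, and let $\nu_\pm$ be the uniform measure on $\{v_{\pm1},-v_{\pm1}\}$. Define
\[
U=\{x:\ |x|\le\beta/4,\ |x_2|\ge\beta/8\},\qquad U_a=\{x\in U:\ |x_1|<a|x_2|/2\},
\]
and $\rho=(1-a^\theta)\Unif(U)+a^\theta\Unif(U_a)$. The volume of $U_a$ satisfies $|U_a|\ge ca$, and $\|\Unif(U_a)\|_q=|U_a|^{-\theta}$. Hence $\|\rho\|_q\le M_0$. For $t=\pm a$, set
\[
\P^t=\alpha\delta_\rho+\beta\frac{1+t}2\delta_{\nu_+}+\beta\frac{1-t}2\delta_{\nu_-}\in\CC_q(\alpha,M).
\]
The Kullback--Leibler divergence between $\P^a$ and $\P^{-a}$ is at most $3a^2$. By Pinsker's inequality, their $n$-fold products are at total variation distance less than $1/2$.

For $x\in U$ and signs $\sigma_+,\sigma_-$, consider
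\[
\Big|\alpha x+\beta\frac{1+t}2\sigma_+v_1+\beta\frac{1-t}2\sigma_-v_{-1}\Big|.
\]
For opposite signs this is at most $\beta/4+\beta|te_1+e_2/2|<\beta$. For a common sign $\sigma$ it equals $|\alpha x+\beta\sigma v_t|$. This is largest, and at least $\beta$, for $\sigma=\sgn(x\cdot v_t)$. If $\bX\sim\rho$, the sign $\sigma=\sgn(\bX\cdot v_t)$ is uniform, by symmetry of $\rho$. The coupling $(\bX,\sigma v_1,\sigma v_{-1})$ is thus optimal, and $\mu^0_{\P^t}$ is the law of $\alpha\bX+\beta\sigma v_t$.

The first coordinate of this vector has sign $\sigma$ and modulus at least $3\beta/4$. The second has the sign of $\bX_2$ and modulus at least $\alpha\beta/16$. Outside $U_a$ we have $\sigma=\sgn\bX_1$ almost surely for both values of $t$, while on $U_a$ we have $\sigma=\sgn(t\bX_2)$. The masses that the two barycenters give to $\{z:z_1z_2>0\}$ therefore differ by $\rho(U_a)\ge a^\theta$. This much mass must move by at least $\alpha\beta/8$, so
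\[
W_r^r(\mu^0_{\P^a},\mu^0_{\P^{-a}})\ge c\,a^\theta.
\]
Le Cam's inequality proves (i).

(ii) Construct $a$ and $\rho$ as in (i), with $\alpha'=(1+\alpha)/2$ in place of $\alpha$. Keep the weights $\alpha$ and $1-\alpha$ in $\P^t$, and take $E=W_2^2(\cdot,\rho)$. Then $J^1_{\P^t}$ is twice the unpenalized functional of (i) for $\alpha'$. Hence $\E W_1(\tilde\bmu,\mu_{\P^t}^1)\ge ca^\theta$ for one of $t=\pm a$.

For $\mu,\eta\in\PP$, let $\mu_*=(\mu+\eta)/2$. By convexity and \eqref{eq:coercive},
\[
d_E(\mu,\eta)\ge2\big(E(\mu)+E(\eta)-2E(\mu_*)\big)=2\big(B_\rho(\mu)+B_\rho(\eta)\big)\ge\frac{W_1^2(\mu,\eta)}{8A\|\rho\|_\infty}.
\]
Since $\|\rho\|_\infty\le Ca^{\theta-1}$, we get $\E d_E(\tilde\bmu,\mu^1_{\P^t})\ge ca^{1+\theta}$, as claimed.

(iii) For an integer $k\ge3$, let $\rho_0$ have density $1+\cos(2\pi kx_1)$ on $[0,1]^d$, and let $\rho_t$ be its translate by $te_1$. For $t\in[1/4,3/4]$, the barycenter of $\P^t=(1-t)\delta_{\rho_0}+t\delta_{\rho_1}$ is $\rho_t$. Moreover $E(\rho_t)\le C$ uniformly in $k$. By Theorem \ref{th:bias}, the function $m(t)=\int\cos(2\pi kx_1)\,d\mu_{\P^t}^\gamma(x)$ satisfies
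\[
\big|m(t)-\tfrac12\cos(2\pi kt)\big|\le C_1k\sqrt\gamma.
\]
Take $k=\lfloor1/(4C_1\sqrt\gamma)\rfloor$, which is at least $3$ if $\gamma\le\gamma_0$. There is an interval $[j/k,(j+\frac12)/k]\subset[1/4,3/4]$ with $j$ an integer, and the values of $m$ at its ends differ by at least $1/2$.

Cut this interval into $N=\lceil2\sqrt n/k\rceil\le C\sqrt{\gamma n}$ equal pieces. One piece $[t,t']$ satisfies $|m(t)-m(t')|\ge1/(2N)$, so the two penalized barycenters are at $\LL^1$ distance at least $1/(2N)$. Since $|t-t'|\le1/(4\sqrt n)$, the Kullback--Leibler divergence between the $n$-fold products is at most $\frac{16}3n|t-t'|^2\le\frac13$. Le Cam's inequality applies, and the expected $\LL^1$ error is at least $c/\sqrt{\gamma n}$. For both penalties $d_E(\mu,\eta)\ge c\|\mu-\eta\|_{\LL^1}^2$, by the Cauchy--Schwarz and Pinsker inequalities respectively. This proves (iii).
\end{proof}

\subsection{Proof of the lower bound in \texorpdfstring{$p$}{p}}

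Let $k\ge2$. An \emph{$(m,h,\ell)$-graph} in $\R^k$ consists of a finite subset $V$ of the closed unit ball, with mutual distances at least $h$, and of $m$ distinct edges $\{z_i^-,z_i^+\}\subset V$ of lengths $\ell_i\in[h,\ell]$, with the following properties.
\begin{enumerate}
\item[(G1)] For all numbers $b_i$ with $|b_i|\le\ell_i^2$, there is $\psi:V\to\R$ such that $\psi(z_i^+)-\psi(z_i^-)=b_i$ for all $i$, and $|\psi(z)-\psi(z')|\le|z-z'|^2$ for all $z,z'\in V$.
\item[(G2)] $\max\{|z-z_i^-|,|z-z_i^+|\}\ge\ell_i$ for all $z\in V$ and all $i$.
\end{enumerate}
On such a graph, optimal transport follows the edges, and barycenters can be computed as on the line.

\begin{lemma}\label{lem:graph}
Given an $(m,h,\ell)$-graph in $\R^k$, let $z_*=9e_1$ and
\[
\delta=\frac h{8\sqrt k},\qquad w=\min\{1,m\delta^k\},\qquad\beta=\frac{(1-\alpha)h}{8\ell}.
\]
For $t\in[0,1]^m$, let
\[
\nu_t=(1-w)\delta_{z_*}+\frac wm\sum_{i=1}^m\big(t_i\delta_{z_i^-}+(1-t_i)\delta_{z_i^+}\big).
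\]
There is a probability measure $\rho$ with $\|\rho\|_\infty\le C(k)$ for which the following holds. For a finitely supported law $\Lambda$ on $[0,1]^m$, with marginals $\Lambda_i$, let $\mu_\Lambda$ be the barycenter of $\P_\Lambda=(1-\beta)\delta_\rho+\beta\int\delta_{\nu_t}\,d\Lambda(t)$. Then, for any two such laws,
\[
W_1(\mu_\Lambda,\mu_{\Lambda'})\ge\frac{w\beta h}m\sum_{i=1}^mW_1(\Lambda_i,\Lambda_i').
\]
\end{lemma}

\begin{proof}
Properties (G1) and (G2) still hold on $V_*=V\cup\{z_*\}$: for (G1), give $\psi(z_*)$ any value taken by $\psi$ on $V$. Let $c_i$ be the midpoint of the $i$-th edge, and let $n_i=(z_i^+-z_i^-)/\ell_i$. If $z\in V_*$ and $v$ is the end of this edge nearest to $z$, then by (G2)
\begin{equation}\label{eq:gabriel}
|z-c_i|^2-\frac{\ell_i^2}4=\frac12\big(|z-z_i^-|^2+|z-z_i^+|^2-\ell_i^2\big)\ge\frac12|z-v|^2.
\end{equation}
Averaging over the two ends $z$ of another edge $j$ gives $|c_i-c_j|^2+(\ell_j^2-\ell_i^2)/4\ge h^2/4$. Exchanging $i$ and $j$, we deduce that $|c_i-c_j|\ge h/2$.

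Let $S_i\subset B(c_i,h/16)$ be a cube of side $\delta$ centered at $c_i$, with one side parallel to $n_i$. Set
\[
\rho=(1-w)\Unif(B(z_*,1))+\frac wm\sum_i\Unif(S_i).
\]
For $x\in S_i$, let $\tau(x)=\frac12+(x-c_i)\cdot n_i/\delta\in[0,1]$. Define $T_t(x)=z_i^-$ if $\tau(x)<t_i$, and $T_t(x)=z_i^+$ otherwise. On $B(z_*,1)$, let $T_t=z_*$. If $\bX\sim\rho$, then $T_t(\bX)\sim\nu_t$.

\emph{The coupling $(T_t(\bX),T_{t'}(\bX))$ is optimal.} Apply (G1) with $b_i=\ell_i^2\sgn(t_i'-t_i)$. The pair $(\psi,-\psi)$ is feasible for the dual problem, and $\psi(T_t(x))-\psi(T_{t'}(x))=|T_t(x)-T_{t'}(x)|^2$ for every $x$.

\emph{The coupling $(\bX,T_t(\bX))$ is optimal.} Let $b_i=\ell_i\delta(1-2t_i)$, so that $|b_i|\le\ell_i^2/4$. By (G1) applied to $4b_i$, there is $\psi$ with increments $b_i$ along the edges and $|\psi(z)-\psi(z')|\le|z-z'|^2/4$ on $V_*$. It suffices to show that $T_t(x)$ minimizes $\Phi_x(z)=|x-z|^2-\psi(z)$ over $V_*$. Let $x\in S_i$. We have
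\[
\Phi_x(z_i^+)-\Phi_x(z_i^-)=2\ell_i\delta\,(t_i-\tau(x)),
\]
so $T_t(x)$ is the better of the two ends. For any other $z\in V_*$, with nearest end $v$, inequality \eqref{eq:gabriel} gives
\[
|x-z|^2-|x-v|^2\ge\tfrac12|z-v|^2-\tfrac h8|z-v|\ge\tfrac14|z-v|^2.
\]
Hence $\Phi_x(z)\ge\Phi_x(v)$. If $x\in B(z_*,1)$ and $z\in V$, then $|z-z_*|\ge8$, so $|x-z|^2-|x-z_*|^2\ge\frac34|z-z_*|^2$. Hence $\Phi_x(z)\ge\Phi_x(z_*)$.

As all pairs are optimally coupled, the multi-marginal formulation shows that $\mu_\Lambda$ is the law of $(1-\beta)\bX+\beta\int T_t(\bX)\,d\Lambda(t)$. Let $H_i$ be the distribution function of $\Lambda_i$. For $\bX=x\in S_i$, this point is
\[
c_i+(1-\beta)(x-c_i)+\beta\ell_i\big(H_i(\tau(x))-\tfrac12\big)n_i\ \in\ B(c_i,h/8).
\]
Its coordinate along $n_i$ is an increasing function of $\tau(x)$, which is uniform on $[0,1]$ given $\bX\in S_i$. The $W_1$ distance between the conditional laws of this coordinate for $\Lambda$ and for $\Lambda'$ is therefore
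\[
\beta\ell_i\int_0^1|H_i-H_i'|=\beta\ell_iW_1(\Lambda_i,\Lambda_i').
\]
Let $g_i$ be a $1$-Lipschitz function on $\R$, with $g_i(0)=0$, that attains this distance in the Kantorovich--Rubinstein formula. Define $f(z)=g_i((z-c_i)\cdot n_i)$ on $B(c_i,h/8)$, and $f=0$ on $B(z_*,1)$. These balls are at mutual distances at least $h/4$, and $|f|\le h/8$. Thus $f$ is $1$-Lipschitz on their union. Testing $\mu_\Lambda-\mu_{\Lambda'}$ against $f$ and using $\ell_i\ge h$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:path}
For every integer $J\ge2$, there is a path $z_0,\dots,z_m$ of distinct points of $\R^2$ which, with $z_i^-=z_{i-1}$ and $z_i^+=z_i$, is an $(m,h,J^2h)$-graph with $m\ge2^J$ and $h\ge2^{-J/2}/(10J^3)$.
\end{lemma}

\begin{proof}
Let $\eta=\arcsin(1/J)$. In the unit disc, take an isosceles triangle with base $[\mathsf a,\mathsf b]$ of length $1$, apex $\mathsf c$ and apex angle $\pi/2+\eta$. Its legs have length $r$, where $r^2=1/(2+2/J)$. It contains two triangles similar to itself, its \emph{children}, with bases $[\mathsf a,\mathsf c]$ and $[\mathsf c,\mathsf b]$. They lie on opposite sides of the axis of symmetry, and are separated at $\mathsf c$ by a wedge of angle $2\eta$. Projecting on the direction of the base, we see that for $x$ in the first child and $y$ in the second,
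\begin{equation}\label{eq:tri}
|x-y|\ge\frac{|x-\mathsf c|+|y-\mathsf c|}J,\qquad \min\{|y-\mathsf a|,|x-\mathsf b|\}\ge\frac{|\mathsf a-\mathsf b|}2.
\end{equation}
Repeat the construction in each child. The bases of the $2^J$ triangles of generation $J$ form a polygonal line from $\mathsf a$ to $\mathsf b$. Each triangle of generation $j\le J$ contains a portion of this line, made of $2^{J-j}$ segments, which joins the ends of its base. Divide each segment into $Q=5J^2$ steps of length $s=r^J/Q$. This gives points $y_0,\dots,y_N$ with $N=Q2^J$. Let $\chi(g)=\min\{g,\frac12\sqrt{Qg}\}$, which is subadditive.

Suppose that $y_i$ belongs to the portion of some triangle, and is $g$ steps away from an end $v$ of that portion. We claim that $|y_i-v|\ge s\chi(g)$. Among this triangle and its descendants, take the smallest whose portion has $v$ as an end and contains $y_i$. Let $j$ be its generation. If $j=J$, then $|y_i-v|=sg$. Otherwise $y_i$ lies in the child far from $v$, and $g\le Q2^{J-j}$. By \eqref{eq:tri} and $r^2\le1/2$,
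\[
|y_i-v|\ge\tfrac12r^j\ge\tfrac12r^J2^{(J-j)/2}\ge\tfrac s2\sqrt{Qg},
\]
which proves the claim.

For $i\ne i'$, take the smallest triangle whose portion contains both indices. Either it is of generation $J$, or the two points lie in different children. In both cases, the claim and \eqref{eq:tri} give
\begin{equation}\label{eq:snow}
|y_i-y_{i'}|\ge\frac sJ\,\chi(|i-i'|).
\end{equation}
In particular, the points are at mutual distances at least $h=s/J$. Since $r^J\ge2^{-J/2}/2$, we have $h\ge2^{-J/2}/(10J^3)$.

Among all finite sequences of points $y_i$ leading from $y_0$ to $y_N$, choose one without repetition, $z_0,\dots,z_m$, that minimizes $\sum_i|z_i-z_{i-1}|^2$. By minimality,
\[
\sum_{j<i\le j'}|z_i-z_{i-1}|^2\le|z_{j'}-z_j|^2\qquad\text{for all }j<j'.
\]
This gives (G2), and also (G1) with $\psi(z_j)=\sum_{i\le j}b_i$. Suppose that an edge joins $y_i$ to $y_{i'}$, and let $g=|i-i'|$. Minimality and \eqref{eq:snow} give
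\[
\frac{s^2}{J^2}\,\chi(g)^2\le|y_i-y_{i'}|^2\le gs^2.
\]
As $Q/4>J^2$, this forces $g\le J^2$. Hence $m\ge N/J^2\ge2^J$, and every edge has length at most $Js=J^2h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lowp}]
The term $n^{-1/2}$ follows from the proof of Theorem \ref{th:lown}(i), since drawing points from the measures cannot increase total variation. We turn to the term in $p$.

Let $K=\lceil\log_2(4np)\rceil$. Let $\pi$ and $\pi'$ be the laws of $j/K$, where $j$ is binomial with parameters $(K,1/2)$, conditioned to be even and odd respectively. We have $\sum_j(-1)^j\binom Kjj^l=0$ for $0\le l<K$, so $\pi$ and $\pi'$ have the same moments of order less than $K$. Their supports are at distance $1/K$, so $W_1(\pi,\pi')\ge1/K$.

We apply Le Cam's inequality to two distributions $\P_\Lambda,\P_{\Lambda'}\in\CC_\infty(\alpha,M)$ given by Lemma \ref{lem:graph}. Under $\P_\Lambda$, the $n$ rows of the data are iid with law $(1-\beta)\rho^{\otimes p}+\beta\int\nu_t^{\otimes p}d\Lambda(t)$. The laws of the data are thus at total variation distance at most $np2^{1-K}\le1/2$, provided that
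\begin{equation}\label{eq:TV}
\TV\Big(\int\nu_t^{\otimes p}\,d\Lambda(t),\int\nu_t^{\otimes p}\,d\Lambda'(t)\Big)\le p\,2^{1-K}.
\end{equation}

\emph{The case $d\ge4$.} Take the disjoint edges $\{z,z+he_1\}$ for $z\in2h\mathbb Z^d\cap B(0,1/2)$. Here $h=c(d)p^{-1/d}\le1/2$ is small enough that the number of edges satisfies $m\ge2p$. This is an $(m,h,h)$-graph, as one sees with $\psi(z_i^\pm)=\pm b_i/2$, and $w$ and $\beta$ are bounded below by constants.

Let $\Lambda=\pi^{\otimes m}$ and $\Lambda'=\pi'^{\otimes m}$. Label each of the $p$ points by the edge on which it falls, or by $z_*$. The law of the labels does not depend on $t$. Given labels in which every edge appears fewer than $K$ times, the law of the points only involves moments of order less than $K$, so it is the same under $\Lambda$ and $\Lambda'$. Some edge appears at least $K$ times with probability at most $m(p/m)^K\le p2^{1-K}$. This proves \eqref{eq:TV}, and Lemma \ref{lem:graph} gives $W_1(\mu_\Lambda,\mu_{\Lambda'})\ge cp^{-1/d}/K$.

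\emph{The case $d=2$.} Use the path of Lemma \ref{lem:path}, with the least $J\ge2$ such that $2^J\ge2\sqrt p$. Let $a_i=\min\{i,m+1-i\}/m$. Let $\Lambda$ and $\Lambda'$ be the laws of the vector
\[
t_i=\tfrac12+(\zeta-\tfrac12)a_i,\qquad 1\le i\le m,
\]
for $\zeta\sim\pi$ and $\zeta\sim\pi'$ respectively. Let $\bar\nu$ be the measure $\nu_t$ obtained for $\zeta=1/2$. An inner vertex $z_i$ has mass $\frac wm(1+t_{i+1}-t_i)$, and the two ends of the path have masses $\frac wmt_1$ and $\frac wm(1-t_m)$. Hence
\[
\nu_t=\big(1+(\zeta-\tfrac12)g\big)\bar\nu,\qquad\text{with }|g|\le2/m\text{ and }\langle g,\bar\nu\rangle=0.
\]
The density of $\nu_t^{\otimes p}$ with respect to $\bar\nu^{\otimes p}$ is $\sum_{I\subset\{1,\dots,p\}}(\zeta-\frac12)^{|I|}\prod_{j\in I}g(x_j)$. The products in this sum are orthogonal in $\LL^2(\bar\nu^{\otimes p})$. In the difference of the two mixture densities, the terms with $|I|<K$ cancel. Since $m^2\ge4p$, the squared $\LL^2$ norm of this difference is at most
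\[
\sum_{l\ge K}\binom pl\big(2\cdot2^{-l}\big)^2\Big(\frac2m\Big)^{2l}\le4\sum_{l\ge K}\Big(\frac p{m^2}\Big)^l\le\frac{16}3\,4^{-K}.
\]
The total variation distance is at most half of the $\LL^2$ norm, so \eqref{eq:TV} holds.

Finally, $W_1(\Lambda_i,\Lambda_i')\ge a_i/K$ and $\frac1m\sum_ia_i\ge\frac14$. Lemma \ref{lem:path} gives $h\ge cp^{-1/4}J^{-3}$, $w\ge cJ^{-6}$ and $\beta\ge cJ^{-2}$. By Lemma \ref{lem:graph},
\[
W_1(\mu_\Lambda,\mu_{\Lambda'})\ge\frac{c\,p^{-1/4}}{J^{11}K}\ge\frac{c\,p^{-1/4}}{\log^{12}(4np)}.
\]

\emph{The case $d=3$.} In the planar construction, replace $\rho$ by $\rho\otimes\Unif([0,1])$ and $\nu_t$ by $\nu_t\otimes\delta_0$. The couplings of Lemma \ref{lem:graph} remain optimal, so the new barycenters project onto $\mu_\Lambda$ and $\mu_{\Lambda'}$. Projection does not increase $W_1$, and \eqref{eq:TV} is unchanged. The same lower bound follows.
\end{proof}

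\begin{thebibliography}{CMRS20}

\bibitem[AC11]{AC11}
M.~Agueh and G.~Carlier.
Barycenters in the Wasserstein space.
\emph{SIAM J. Math. Anal.}, 43(2):904--924, 2011.

\bibitem[ALP20]{ALP20}
A.~Ahidar-Coutrix, T.~Le~Gouic, and Q.~Paris.
Convergence rates for empirical barycenters in metric spaces: curvature, convexity and extendable geodesics.
\emph{Probab. Theory Related Fields}, 177:323--368, 2020.

\bibitem[Ass83]{Ass83}
P.~Assouad.
Plongements lipschitziens dans $\R^n$.
\emph{Bull. Soc. Math. France}, 111:429--448, 1983.

\bibitem[AT07]{AT07}
R.~J. Adler and J.~E. Taylor.
\emph{Random Fields and Geometry}.
Springer, 2007.

\bibitem[BCP19]{BCP19}
J.~Bigot, E.~Cazelles, and N.~Papadakis.
Penalization of barycenters in the Wasserstein space.
\emph{SIAM J. Math. Anal.}, 51(3):2261--2285, 2019. arXiv:1606.01025.

\bibitem[BGKL18]{BGKL18}
J.~Bigot, R.~Gouet, T.~Klein, and A.~L\'opez.
Upper and lower risk bounds for estimating the Wasserstein barycenter of random measures on the real line.
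\emph{Electron. J. Stat.}, 12(2):2253--2289, 2018.

\bibitem[Bro76]{Bro76}
E.~M. Bronshtein.
$\varepsilon$-entropy of convex sets and functions.
\emph{Siberian Math. J.}, 17:393--398, 1976.

\bibitem[CDM24]{CDM24}
G.~Carlier, A.~Delalande, and Q.~M\'erigot.
Quantitative stability of barycenters in the Wasserstein space.
\emph{Probab. Theory Related Fields}, 188:1257--1286, 2024. arXiv:2209.10217.

\bibitem[CDM25]{CDM25}
G.~Carlier, A.~Delalande, and Q.~M\'erigot.
Quantitative stability of the pushforward operation by an optimal transport map.
\emph{Found. Comput. Math.}, 25, 2025.

\bibitem[CEK21]{CEK21}
G.~Carlier, K.~Eichinger, and A.~Kroshnin.
Entropic-Wasserstein barycenters: PDE characterization, regularity, and CLT.
\emph{SIAM J. Math. Anal.}, 53(5):5880--5914, 2021.

\bibitem[Chi23]{Chi23}
L.~Chizat.
Doubly regularized entropic Wasserstein barycenter.
arXiv:2303.11844, 2023.

\bibitem[CMRS20]{CMRS20}
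S.~Chewi, T.~Maunu, P.~Rigollet, and A.~J. Stromme.
Gradient descent algorithms for Bures--Wasserstein barycenters.
In \emph{Conference on Learning Theory}, PMLR 125, 2020.

\bibitem[CRL+20]{CRL20}
L.~Chizat, P.~Roussillon, F.~L\'eger, F.-X. Vialard, and G.~Peyr\'e.
Faster Wasserstein distance estimation with the Sinkhorn divergence.
In \emph{Advances in Neural Information Processing Systems} 33, 2020.

\bibitem[Esc23]{Esc23}
P.~Escande.
On the concentration of the minimizers of empirical risks.
arXiv:2304.00809, 2023.

\bibitem[Fan53]{Fan53}
K.~Fan.
Minimax theorems.
\emph{Proc. Natl. Acad. Sci. USA}, 39:42--47, 1953.

\bibitem[For26]{For26}
W.~Ford.
Quantitative stability, coercivity and uniqueness of optimal transport plans.
arXiv:2609.35574, 2026.

\bibitem[HZ26]{HZ26}
B.-X. Han and Z.-N. Zhu.
Two-mode stability for multi-marginal optimal transport maps.
arXiv:2606.23037, 2026.

\bibitem[LGL17]{LGL17}
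T.~Le~Gouic and J.-M. Loubes.
Existence and consistency of Wasserstein barycenters.
\emph{Probab. Theory Related Fields}, 168:901--917, 2017.

\bibitem[LNS99]{LNS99}
O.~Lepski, A.~Nemirovski, and V.~Spokoiny.
On estimation of the $L_r$ norm of a regression function.
\emph{Probab. Theory Related Fields}, 113:221--253, 1999.

\bibitem[LPRS23]{LPRS23}
T.~Le~Gouic, Q.~Paris, P.~Rigollet, and A.~J. Stromme.
Fast convergence of empirical barycenters in Alexandrov spaces and the Wasserstein space.
\emph{J. Eur. Math. Soc.}, 25(6):2229--2250, 2023.

\bibitem[LZC26]{LZC26}
P.~Li, C.~Zhu, and X.~Chen.
Smoothed estimation of Wasserstein barycenters.
arXiv:2605.03300, 2026.

\bibitem[Mau16]{Mau16}
A.~Maurer.
A vector-contraction inequality for Rademacher complexities.
In \emph{Algorithmic Learning Theory}, pages 3--17. Springer, 2016.

\bibitem[McD89]{McD89}
C.~McDiarmid.
On the method of bounded differences.
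In \emph{Surveys in Combinatorics}, pages 148--188. Cambridge University Press, 1989.

\bibitem[M\'er26]{Mer26}
Q.~M\'erigot.
Sharp stability of Brenier maps via quantitative regularity of potentials.
HAL preprint hal-05616391, 2026.

\bibitem[SSSS10]{SSSS10}
S.~Shalev-Shwartz, O.~Shamir, N.~Srebro, and K.~Sridharan.
Learnability, stability and uniform convergence.
\emph{J. Mach. Learn. Res.}, 11:2635--2670, 2010.

\bibitem[Vil03]{Vil03}
C.~Villani.
\emph{Topics in Optimal Transportation}.
American Mathematical Society, 2003.

\end{thebibliography}

\end{document}
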